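\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Lower semicontinuity of Lagrangian volume via barcodes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the volume of a closed monotone Lagrangian submanifold is lower semicontinuous for the Hofer and spectral distances, as conjectured by \c{C}ineli--Ginzburg--G\"urel. Outside one degenerate case, the loss of volume is at most linear in the distance, for every Riemannian metric. We also prove a local form of Oh's conjecture: the Clifford tori in \(\C^n\) and \(\CP^n\) minimize volume in a Hofer neighborhood. The proofs use Legendrian lifts, and the relation between the lengths of bars and the slopes of a front.
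\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}
Symplectic rigidity has been known to constrain Riemannian volume since Kleiner and Oh showed that \(\mathbb{RP}^n\subset\CP^n\) has the least volume in its Hamiltonian isotopy class (\cite{Oh90}). Viterbo later bounded the volume of a Lagrangian in \(\C^n\) from below in terms of its displacement energy (\cite{Vi}). These results concern a whole isotopy class. Here we study how volume varies inside the class, with respect to the metrics of symplectic topology.

Let \((M^{2n},\omega)\) be closed or convex at infinity. Let \(L\subset M\) be a closed, connected, monotone Lagrangian: \(\omega=\kappa\mu\) on \(\pi_2(M,L)\) for some \(\kappa\geq0\), where \(\mu\) is the Maslov class, and the minimal Maslov number is at least 2. We call \(L\) \emph{exceptional} if \(\kappa=0\) and \(\mu\) takes an odd value. Such an \(L\) is both weakly exact and non-orientable. For a compactly supported Hamiltonian \(H\), let \(\gamma(H)\) denote any one of the following: its Hofer norm, its spectral norm in the Floer theory of \(M\), or, when \(L\) is wide, its spectral norm in the Floer theory of \(L\). For \(L'\) Hamiltonian isotopic to \(L\) put
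\[ d(L,L')=\inf\{\gamma(H) : \varphi^1_H(L)=L'\}. \]

A Lagrangian which is \(d\)-close to \(L\) need not lie near \(L\), and its volume can be arbitrarily large. \c{C}ineli, Ginzburg and G\"urel conjectured that volume, taken in a compatible metric, is nevertheless lower semicontinuous for \(d\). They proved this in two cases: when \(L\) is a torus, and when \(M\) is K\"ahler with a large group of Hamiltonian isometries, such as \(\C^n\) or \(\CP^n\) (\cite{CGG}; see also the recent account \cite[\S4.3]{CGGM}).

Our main theorem proves the conjecture, with a rate:
\begin{theorem}\label{thm:main}
Let \(U\) be a neighborhood of \(L\).
\begin{itemize}
\item[(a)] If \(L\) is not exceptional, then for every Riemannian metric on \(M\) there is a constant \(C\) such that all \(L'\) Hamiltonian isotopic to \(L\) satisfy
\[ \vol(L'\cap U)\geq \vol(L)-C\,d(L,L'). \]
\item[(b)] For every \(L\) and every compatible metric, \(\liminf\vol(L_j\cap U)\geq\vol(L)\) whenever \(d(L,L_j)\to0\).
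\end{itemize}
\end{theorem}
The linear rate is optimal, since the volume drops to first order along some Hamiltonian flow unless \(L\) is \emph{Hamiltonian stationary}. A stationary \(L\) is \emph{stable} if the second variation of volume along Hamiltonian deformations is non-negative. It is \emph{rigid} if every null direction comes from a one-parameter group of Hamiltonian isometries of \(M\). For such Lagrangians no volume is lost at all:
\begin{theorem}\label{thm:oh}
Suppose \(L\) is not exceptional, and is stationary, stable and rigid for a compatible metric. Then there is \(\epsilon>0\) such that \(\vol(L')\geq\vol(L)\) whenever \(d(L,L')<\epsilon\). This applies to the monotone Clifford tori in \(\C^n\) and \(\CP^n\), for all \(n\).
\end{theorem}
Oh proved that the Clifford tori are stable, and conjectured that they minimize volume in their Hamiltonian isotopy classes (\cite{Oh90,Oh93}). We do not prove this global statement, whose analog fails for many non-monotone tori (\cite{Vi,IO}).

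The method comes from Kilgore's proof of Legendrian non-squeezing (\cite{Ki}), which builds on the rulings of Chekanov--Pushkar (\cite{CP}). Kilgore lifts a Lagrangian to the pre-quantization and pairs the sheets of its front into bars. The length of a bar changes at a rate equal to the difference of the slopes at its ends, so a geometrically small Legendrian has only short bars. We use this relation in the opposite direction. If \(L'\) is \(d\)-close to \(L\), then every bar that \(L'\) has in excess of \(L\) is short. The slopes at the two ends of such bars must therefore cancel on average, and sums of slopes are integrals of differential forms.

To state the outcome, take \(U\) to be a Weinstein neighborhood. In Sections \ref{sec:lifts} and \ref{sec:barcodes} we attach to each \(L'\) with \(d(L,L')<\delta\) a Legendrian \(\Lambda\subset U\times\R_t\), called a \emph{\(\delta\)-lift}. The lift of \(L\) itself is denoted \(\Lambda_0\). Forms on \(U\times\R\) are twisted by the orientation bundle of \(L\).
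\begin{theorem}\label{thm:forms}
Suppose \(L\) is not exceptional. There is a neighborhood \(U_0\subset U\) of \(L\) with the following property. For every compactly supported twisted \(n\)-form \(\beta\) on \(U_0\times\R\) there is a constant \(C\) such that every \(\delta\)-lift \(\Lambda\) of every \(L'\) satisfies
\[ \Big|\int_\Lambda\partial_t\beta-\int_{\Lambda_0}\partial_t\beta\Big|\leq C\,\delta\,\big(1+\vol(L'\cap U)\big). \]
\end{theorem}

\begin{remark}
Several other ingredients have precedents. Averaging Floer barcodes over a family of test Lagrangians is the tomograph method of \cite{CGG2,CGG}, where the bars are counted without signs. Cohen-Steiner and Edelsbrunner combined the stability of barcodes with integral geometry to compare the lengths of Fr\'echet-close curves (\cite{CE}). Fu showed that signed counts of tangencies determine a Legendrian cycle (\cite{Fu}). Theorem \ref{thm:oh} is a Hamiltonian analog of the local minimality of strictly stable minimal submanifolds (\cite{Wh,IM}).
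\end{remark}

\subsection{Outline of the paper}
Section \ref{sec:prelim} constructs the lifts and records a Crofton formula. Section \ref{sec:curves} illustrates the mechanism for curves. In Section \ref{sec:invariants} we introduce barcodes and their signed sums, and in Section \ref{sec:short} we prove Theorem \ref{thm:forms}. Theorems \ref{thm:main} and \ref{thm:oh} are proved in Sections \ref{sec:lsc} and \ref{sec:min}.

\section{Geometric preliminaries}\label{sec:prelim}
Shrinking \(U\), we identify it with \(\{|\xi|<\rho\}\subset T^*L\), by a symplectic chart which extends to a larger disk bundle. If the metric is compatible, we choose the chart so that the fibers meet \(L\) orthogonally. We write \(\pi(x,\xi)=x\), and use the conventions \(\omega=d\xi\wedge dx\) and \(\iota_{X_H}\omega=-dH\). Let \(A\) be the positive generator of \(\omega(\pi_2(M,L))\), with \(A=\infty\) if this group is trivial, and put \(J=(-A/2,A/2)\). Except in Section \ref{sec:exceptional}, we assume that \(L\) is not exceptional.

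\subsection{Legendrian lifts}\label{sec:lifts}
Let \(L'=\varphi^1_H(L)\). A point \(z=\varphi^1_H(z_0)\in L'\cap U\) determines a path with ends on \(L\): follow the trajectory of \(H\) from \(z_0\) to \(z\), and then the straight segment in the fiber from \(z\) to \(\pi(z)\). A \emph{capping} is a half-disk \(u\) in \(M\) bounded by this path and an arc in \(L\). Put
\[ t(z,u)=\int u^*\omega-\int_0^1H_s(\varphi^s_H(z_0))\,ds, \]
and let \(\Lambda_H\subset U\times\R\) be the set of all points \((z,t(z,u))\).

By the first variation formula for the action, \(dt=\xi\,dx\) on \(\Lambda_H\). Thus \(\Lambda_H\) is a properly embedded Legendrian which covers a union of components of \(L'\cap U\). Its heights over a given point differ by multiples of \(A\), so for finite \(A\) it descends to the pre-quantization \(U\times\R/A\Z\). In all cases the part of \(\Lambda_H\) in \(U\times J\) projects injectively to \(L'\). Adding a constant to \(H\) translates \(\Lambda_H\) vertically. For \(H=0\) we get \(\Lambda_0\), which meets \(U\times J\) in \(L\times\{0\}\).

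Given an orientation of \(T_{\pi(z)}L\), transport it to \(z_0\) along the boundary arc of \(u\) and push it forward by \(\varphi^1_H\). Two cappings of equal area differ by a disk of even Maslov index, so they give the same orientation of \(T_zL'\). This identifies the orientation bundle of \(\Lambda_H\) with the pullback of that of \(L\). Hence twisted \(n\)-forms can be integrated over \(\Lambda_H\).

\subsection{Test graphs and Crofton's formula}\label{sec:crofton}
Call \(f\in C^\infty(L)\) \emph{small} if \(|df|<\rho\), and let \(\Gamma_f\subset U\) be the graph of \(df\). For a lift \(\Lambda\) put
\[ \Lambda(f)=\{(x,\xi,t)\in\Lambda:\xi=df(x)\}. \]
The \emph{height} of \(p\in\Lambda(f)\) is \(a(p)=t-f(x)\). If \(\Gamma_f\) is transverse to \(L'\), then \(p\) has an intersection sign \(\sgn(p)\). In a chart on \(L\), it is the sign on \(T_p\Lambda\) of
\[ \vartheta_f=\bigwedge_{i=1}^n\Big(d\xi_i-\sum_j\partial_i\partial_jf\,dx_j\Big). \]

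Fix a finite dimensional space \(\cF\subset C^\infty(L)\) which surjects onto the 2-jets at every point, and a Lebesgue measure \(\lambda\) on \(\cF\). Splitting this surjection gives a linear differential operator \(\sigma:C^\infty(L)\to C^\infty(L,\cF)\) of order two, such that the function \(\sigma h(x)\in\cF\) has the same 2-jet at \(x\) as \(h\). Fix an open ball \(B\subset\cF\) about \(0\) and a number \(c_0>0\) such that \(f+h\) is small for all \(f\in\overline B\) and \(\|h\|_{C^2}\leq c_0\). Below, \(h\) always satisfies this bound. Put
\[ U_0=\{(x,df(x)):x\in L,\ f\in B\}. \]

A \emph{weight} is a function \(w\in C_c^\infty(L\times B\times\R)\). We set
\[ I_\Lambda(w;h)=\int_B\ \sum_{p\in\Lambda(f+h)}\sgn(p)\,w\big(x(p),f,a(p)\big)\,d\lambda(f). \]
The pairs \((p,f)\) with \(p\in\Lambda(f+h)\) form an oriented manifold, because \(f\mapsto df(x)\) is surjective. Its projection to \(\Lambda\) is a submersion, and its projection to \(B\) has local degree \(\sgn(p)\) at regular points. By Sard's theorem the integrand is defined almost everywhere. Integrating \(w\,d\lambda\) over this manifold by means of each projection gives \(I_\Lambda(w;h)=\int_\Lambda\Theta(w;h)\), where
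\begin{equation}\label{eq:crofton}
\Theta(w;h)=\int_B w\big(x,f,t-(f+h)(x)\big)\ \delta_0\big(\xi-d(f+h)(x)\big)\ \vartheta_{f+h}\ d\lambda(f).
\end{equation}
Here \(\delta_0\) is the Dirac mass, so the integral is over an affine subspace of \(\cF\), and \(\Theta(w;h)\) is a smooth twisted form with compact support.

The same formula holds for unsigned counts on \(L'\), with \(|\vartheta_{f+h}|\) in place of \(\vartheta_{f+h}\). In particular,
\begin{equation}\label{eq:count}
\int_B\#(L'\cap\Gamma_{f+h})\,d\lambda(f)\leq C\vol(L'\cap U),
\end{equation}
with \(C\) independent of \(L'\) and \(h\).

Over a given \(x\), formula \eqref{eq:crofton} involves \(h\) only through its 2-jet at \(x\). We may therefore absorb \(h\) by translating the variable \(f\). Provided that \(w^h\) is again a weight, this gives
\begin{equation}\label{eq:shift}
I_\Lambda(w;h)=I_\Lambda(w^h;0),\qquad w^h(x,f,a):=w\big(x,f-\sigma h(x),a\big).
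\end{equation}

\section{Fronts of curves}\label{sec:curves}
This section is an informal illustration and is not used later. Let \(L'\subset T^*S^1\) be a generic curve at distance less than \(\delta\) from the zero section. Its lift has a front in \(S^1\times\R\), with \(N(x)\) strands over \(x\). A generating family pairs all of these strands but one. Paired strands run in opposite directions and differ in height by \(O(\delta)\). After a vertical translation, the remaining strand has height \(O(\delta)\).

Let \(u(x)=\sum\pm t\) be the sum of the heights, signed by direction. Then \(u=O(\delta N)\). On the other hand, \(u\) is continuous across cusps, and \(u'=\sum\pm\xi\) is the signed sum of the slopes. So for any function \(g\) on \(S^1\),
\[ \Big|\int_{L'}g(x)\,\xi\,dx\Big|=\Big|\int_{S^1}g'u\,dx\Big|\leq C\delta\,\|g'\|_\infty\operatorname{length}(L'). \]
In general there are no fibers with which to do Floer theory, so we use the graphs \(\Gamma_f\) instead. The front then lies over the space of functions \(f\), and the slope of the sheet \(p\) in the direction \(g\) is \(-g(x(p))\).

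\section{The invariants}\label{sec:invariants}
\subsection{Barcodes}\label{sec:barcodes}
Let \(f\) be small, and regard it as a Hamiltonian by cutting off \(f\circ\pi\) outside \(U\). Its flow carries \(\Gamma_f\) to \(L\) along the fibers. Let \(H*f\) be the Hamiltonian which runs \(H\) and then \(f\). Its chords from \(L\) to \(L\) are the paths of Section \ref{sec:lifts} for \(z\in L'\cap\Gamma_f\). So its capped chords, with cappings of equal area identified, are the points of \(\Lambda_H(f)\), and their actions are the heights.

Suppose \(\Gamma_f\) is transverse to \(L'\). Then these points generate the filtered Floer complex of \(H*f\) over \(\mathbb F_2\) (see \cite{LZ,KS}). It is graded by \(\Z\) if \(\kappa>0\) and by \(\Z/2\) if \(\kappa=0\), and it is finite dimensional in each degree. A loop of Lagrangian planes has even Maslov index exactly when it preserves orientation. Hence \((-1)^{\deg p}=\sgn(p)\) up to a sign depending only on \(n\), which we absorb into the grading.

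Let \(\cB(\Lambda_H,f)\) be the barcode of this complex. The finite ends of its bars correspond bijectively to the points of \(\Lambda_H(f)\), and lie at their heights. Every bar has positive length, and the two ends of a finite bar have opposite signs.

The only further input from Floer theory is the stability theorem, in the following form.
\begin{theorem}[\cite{KS}]\label{thm:stability}
Suppose \(\gamma(H)<\delta\). Then there is a constant \(c\) such that, for every small \(f\) with \(\Gamma_f\) transverse to \(L\) and \(L'\), the filtered Floer homologies of \((H+c)*f\) and of \(f\) are \(\delta\)-interleaved by maps of degree zero.
\end{theorem}
For the Hofer norm this is the usual energy estimate for continuation maps. For the spectral norms it is given by the filtered continuation elements of Kislev--Shelukhin. We recall why \(c\) does not depend on \(f\). The interleaving maps are the products with cycles representing the unit in the Floer complexes (ambient or Lagrangian) of \(H\) and of its inverse. Up to an arbitrarily small error, they raise the action by at most the spectral invariants of these two units. Those two numbers depend only on \(H\), and their sum is \(\gamma(H)\).

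\begin{definition}
A \(\delta\)-lift of \(L'\) is a Legendrian \(\Lambda=\Lambda_{H+c}\), where \(\varphi^1_H(L)=L'\), \(\gamma(H)<\delta\), and \(c\) is as in Theorem \ref{thm:stability}.
\end{definition}
Interleaved persistence modules have matched barcodes (\cite{BL}). So for a \(\delta\)-lift there is a degree-preserving partial matching between \(\cB(\Lambda,f)\) and \(\cB(\Lambda_0,f)\) which moves the ends of bars by at most \(\delta\), and which leaves unmatched only bars of length at most \(2\delta\).

\subsection{Signed sums}
From now on \(\Lambda\) is a \(\delta\)-lift of \(L'\). We write
\[ V=1+\vol(L'\cap U),\qquad \Delta I=I_\Lambda-I_{\Lambda_0}. \]
\begin{lemma}\label{lem:euler}
Let \(K\subset\R\) be compact, and let \(v=v(f,a)\) be a weight which is independent of \(x\) and supported in \(\{a\in K\}\). Then
\[ |\Delta I(v;h)|\leq C_K\,\delta\,V\,\|v\|_{C^1}. \]
\end{lemma}
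\begin{proof}
Fix a generic \(f\in B\), and put \(\phi=v(f,\cdot)\) and \(\phi(\infty)=0\). A bar of degree \(k\) with ends \(a<b\) contributes \((-1)^k(\phi(a)-\phi(b))\) to \(\sum\sgn(p)\phi(a(p))\). Compare the sums for \(\Lambda(f+h)\) and \(\Lambda_0(f+h)\) by means of the matching. Each pair of matched ends, and each unmatched bar, contributes at most \(2\delta\|\phi'\|_\infty\) to the difference. It contributes nothing unless one of the ends involved lies in \(K\). Since heights over one point differ by multiples of \(A\), the number of ends in \(K\) is at most
\[ C_K\big(\#(L'\cap\Gamma_{f+h})+\#(L\cap\Gamma_{f+h})\big). \]
Now integrate over \(f\) and use \eqref{eq:count}.
\end{proof}

\section{Short bars}\label{sec:short}
In this section we prove Theorem \ref{thm:forms}. Lemma \ref{lem:euler} concerns only the heights of intersection points. We must extend it to weights which also depend on their positions.

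\subsection{Heights and slopes}
\begin{lemma}\label{lem:slope}
Let \(v=v(f,a)\) be a weight, \(g\in C^\infty(L)\), and \(\epsilon\|g\|_{C^2}\leq c_0\). For any lift \(\Lambda\),
\[ I_\Lambda(v;\epsilon g)-I_\Lambda(v;0)=-\int_0^\epsilon I_\Lambda(g\,\partial_av;\tau g)\,d\tau. \]
\end{lemma}
\begin{proof}
The triples \((p,\tau,f)\in\Lambda\times[0,\epsilon]\times B\) with \(p\in\Lambda(f+\tau g)\) form an oriented manifold with boundary over \(\tau=0,\epsilon\). On it consider the height \(a=t-f(x)-\tau g(x)\). Since \(dt=\xi\,dx\) and \(\xi=d(f+\tau g)(x)\), the terms of \(da\) involving \(dx\) cancel. Hence \(da=-g(x)\,d\tau\) modulo the differentials of the coordinates on \(\cF\), and
\[ d\big(v(f,a)\,d\lambda\big)=-g\,\partial_av\;d\tau\wedge d\lambda. \]
The form \(v\,d\lambda\) has compact support, because \(\Lambda\) is properly embedded. The lemma is now Stokes' theorem.
\end{proof}

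Define a distribution of order at most one on \(L\times B\times\R\) by
\[ R(w)=\Delta I(\partial_aw;0). \]
For \(g,v,\epsilon\) as in the lemma, put
\begin{equation}\label{eq:average}
[g,v]_\epsilon=\frac{g(x)}{\epsilon}\int_0^\epsilon v\big(f-\tau\,\sigma g(x),a\big)\,d\tau .
\end{equation}
Suppose that \(v\) is supported in \(\{a\in K\}\), and that the translates of \(v\) in this formula are weights. Then \eqref{eq:shift} and Lemmas \ref{lem:slope} and \ref{lem:euler} give
\begin{equation}\label{eq:basic}
\big|R([g,v]_\epsilon)\big|=\frac{|\Delta I(v;\epsilon g)-\Delta I(v;0)|}{\epsilon}\leq\frac{2C_K\,\delta\,V}{\epsilon}\,\|v\|_{C^1}.
\end{equation}

\subsection{Removing the average}
The function \([g,v]_\epsilon\) is within \(O(\epsilon)\) of \(gv\), so \eqref{eq:basic} already shows that \(R(gv)=O(\sqrt\delta\,V)\). To get a bound linear in \(\delta\), we apply \eqref{eq:basic} again to the error, and iterate.

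In the next lemma we work in coordinates \((x,f,a)\in\R^D\) and write \(Q_r=(-r,r)^D\). The operator \(\sigma\) has coefficients which are smooth on \([-2,2]^n\).
\begin{lemma}\label{lem:iterate}
Let \(R\) be a distribution of order at most one on \(Q_2\), and let \(c_1>0\) be small. Suppose that
\[ |R([g,v]_\epsilon)|\leq E\,\|v\|_{C^1}/\epsilon \]
whenever \(gv\) is supported in \(Q_{3/2}\) and \(\epsilon\|g\|_{C^2}\leq c_1\). Put \(m=2D+6\). Then \(|R(w)|\leq CE\|w\|_{C^m}\) for all \(w\in C_c^\infty(Q_1)\), where \(C\) depends only on \(D\), \(\sigma\) and \(c_1\).
\end{lemma}
\begin{proof}
For \(1\leq r\leq3/2\), let \(N(r)\) be the least constant such that \(|R(w)|\leq N(r)\|w\|_{C^m}\) on \(C^\infty_c(Q_r)\). It is finite. Let \(\eta>0\) satisfy \(r+2\eta\leq3/2\), and let \(w\in C^\infty_c(Q_r)\).

Expand \(w\) in a sine series on \(Q_2\). Multiply the series by a product of one-variable cutoffs which equals 1 on \(Q_r\) and is supported in \(Q_{r+\eta}\). This gives
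\[ w=\sum_{k\in\Z_{>0}^D}w_k\,g_k(x)\,v_k(f,a),\qquad |w_k|\leq C|k|^{-m}\|w\|_{C^m}, \]
with convergence in \(C^1\). The derivatives of order \(j\) of \(g_k\) and \(v_k\) are bounded by \(C_j\nu^j\), where \(\nu=|k|/\eta\).

For small \(\theta>0\) put \(\epsilon_k=\theta\,\nu^{-3}|k|^{-D-1}\). Then \(\epsilon_k\|g_k\|_{C^2}\leq C\theta\eta\). So the hypothesis applies, and \([g_k,v_k]_{\epsilon_k}\) is supported in \(Q_{r+2\eta}\). Now dilate all the coordinates by \(\nu\). In the new coordinates \(g_k\) and \(v_k\) have uniformly bounded derivatives. For \(\tau\leq\epsilon_k\), the displacement \(\tau\,\sigma g_k\) and its derivatives are \(O(\epsilon_k\nu^3)\). Returning to the old coordinates, we find
\[ \big\|g_kv_k-[g_k,v_k]_{\epsilon_k}\big\|_{C^m}\leq C\theta\,|k|^{-D-1}\nu^m. \]
Therefore
\[ |R(g_kv_k)|\leq CE\,\theta^{-1}\nu^4|k|^{D+1}+C\theta\,|k|^{-D-1}\nu^m\,N(r+2\eta). \]
Multiply by \(|w_k|\) and sum. By the choice of \(m\), both sums are multiples of \(\sum|k|^{-D-1}<\infty\), and we obtain
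\[ N(r)\leq CE\,\theta^{-1}\eta^{-4}+C\theta\,\eta^{-m}N(r+2\eta). \]
Take \(\theta=c\eta^m\) with \(c\) sufficiently small. Then
\[ N(r)\leq C'E\,\eta^{-m-4}+2^{-m-5}N(r+2\eta). \]
Start from \(r=1\) and apply this with \(\eta=2^{-j-3}\) for \(j=0,1,2,\ldots\). The radii stay below \(3/2\), so the remainder tends to zero. Hence
\[ N(1)\leq C'E\sum_{j\geq0}2^{-j(m+5)}\,2^{(j+3)(m+4)}\leq C''E.\qedhere \]
\end{proof}

By a partition of unity, any weight is a finite sum of weights, each supported in the cube \(Q_1\) of a relatively compact product chart \(Q_2\subset L\times B\times\R\) which is affine in \((f,a)\). In each chart, \eqref{eq:basic} is the hypothesis of Lemma \ref{lem:iterate}, with \(E\) a constant multiple of \(\delta V\). We conclude:
\begin{corollary}\label{cor:weights}
For every weight \(w\) there is a constant \(C_w\), independent of \(L'\), \(\delta\) and \(\Lambda\), such that \(|R(w)|\leq C_w\,\delta\,V\).
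\end{corollary}

\subsection{From weights to forms}
\begin{lemma}\label{lem:span}
For every compactly supported twisted \(n\)-form \(\beta\) on \(U_0\times\R\) there is a weight \(w\) such that \(\beta-\Theta(w;0)\) vanishes on all Legendrian planes.
\end{lemma}
\begin{proof}
Let \(\mathcal E\) be the bundle of twisted \(n\)-forms modulo those which vanish on all Legendrian planes. The forms \(\Theta(w;0)\) are a module over \(C^\infty(U_0\times\R)\): to multiply \(\Theta(w;0)\) by \(\psi\), multiply \(w\) by \(\psi(x,df(x),a+f(x))\). By a partition of unity, it suffices to show that their values span \(\mathcal E\) at each point \((x,\xi,t)\).

A linear functional on this fiber of \(\mathcal E\) is a linear combination \(P\) of \(n\)-vectors of Legendrian planes. Projecting along the \(t\)-axis, we regard these as Lagrangian planes in \(\R^{2n}\). Suppose that \(P\) annihilates every \(\Theta(w;0)\). By \eqref{eq:crofton}, \(\vartheta_f(P)=0\) for all \(f\in B\) with \(df(x)=\xi\). The Hessians of these functions at \(x\) fill a non-empty open set of symmetric matrices \(S\). Since \(\bigwedge(d\xi-S\,dx)(P)\) is a polynomial in \(S\), it vanishes for every symmetric \(S\).

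Up to a non-zero factor, this expression is the Euclidean inner product of \(P\) with the unit \(n\)-vector of the orthogonal complement of the graph of \(S\). These complements are dense in the Lagrangian Grassmannian. So \(P\) is orthogonal to every Lagrangian \(n\)-vector, hence to itself, and \(P=0\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:forms}]
Choose \(w\) as in Lemma \ref{lem:span}. Vertical translations preserve Legendrian planes, so \(\partial_t\beta\) agrees on such planes with \(\partial_t\Theta(w;0)=\Theta(\partial_aw;0)\). The difference of the two integrals in the theorem is therefore \(R(w)\), and Corollary \ref{cor:weights} applies.
\end{proof}

\section{Lower semicontinuity}\label{sec:lsc}
\subsection{The linear bound}\label{sec:linear}
The Levi-Civita connection of \(L\) defines horizontal planes on \(U\), which are tangent to \(L\) along \(L\). Let \(\alpha_0\) be the twisted \(n\)-form which assigns to an \(n\)-vector the signed volume of its orthogonal projection to the horizontal plane. Choose \(\chi\in C_c^\infty(U_0)\) with values in \([0,1]\), equal to 1 exactly on \(L\). Choose \(\Phi\in C_c^\infty(J)\) with \(\Phi'(0)=1\) and \(|\Phi'|<1\) elsewhere. Put
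\begin{equation}\label{eq:alpha}
\alpha=\partial_t\big(\Phi(t)\,\chi\,\alpha_0\big)=\Phi'(t)\,\chi\,\alpha_0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
We may assume \(\vol(L'\cap U)\leq\vol(L)\). Let \(\delta>d(L,L')\), and let \(\Lambda\) be a \(\delta\)-lift. We have \(\int_{\Lambda_0}\alpha=\vol(L)\). The form \(\alpha\) has comass at most 1, and the part of \(\Lambda\) in \(U\times J\) projects injectively to \(L'\cap U\). So Theorem \ref{thm:forms} gives
\[ \vol(L'\cap U)\geq\int_\Lambda\alpha\geq\vol(L)-C\delta\,\big(1+\vol(L)\big). \]
Now let \(\delta\) decrease to \(d(L,L')\).
\end{proof}

The same argument gives an integral counterpart to the inequality of Joksimovi\'c--Seyfaddini (\cite{JS}), which bounds the \(C^0\) distance from \(\varphi\) to the identity by \(C\sqrt{\gamma(\varphi)}\,\|D\varphi\|_\infty\).
\begin{corollary}
On a closed monotone symplectic manifold, every Hamiltonian diffeomorphism \(\varphi\), with spectral norm \(\gamma(\varphi)\), satisfies
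\[ \int_M\dist(z,\varphi(z))^2\,\omega^n\leq C\,\gamma(\varphi)\,\vol(\operatorname{graph}\varphi). \]
\end{corollary}
\begin{proof}
The diagonal of \(M\times\overline M\) is wide and orientable, and its spectral norm is that of \(M\) (\cite{LZ}). Apply Theorem \ref{thm:forms} to \(\Phi(t)\,\chi\,\mathrm{pr}_1^*\omega^n\), with \(\chi\) chosen so that \(1-\chi\geq c\dist^2\). As above, this bounds \(\int_M(1-\chi(z,\varphi(z)))\,\omega^n\) by \(C\gamma(\varphi)(1+\vol(\operatorname{graph}\varphi))\). The volume of a graph is at least \(\vol(M)\), so the term 1 can be absorbed.
\end{proof}

\subsection{The exceptional case}\label{sec:exceptional}
If \(L\) is exceptional there are no signs, but the ungraded barcodes still exist and are stable. For these Lagrangians we localize the unsigned count which is used for tori in \cite{CGG}.

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
By part (a) we may assume that \(L\) is exceptional, and we may assume that \(\vol(L_j\cap U)\) is bounded. Suppose \(\Gamma_F\) is transverse to \(L\) and to all the \(L_j\). The finitely many bars of \(\cB(\Lambda_0,F)\) have positive length, so all of them are matched for large \(j\). Each intersection point has at most one lift, so
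\[ \liminf_j\#(L_j\cap\Gamma_F)\geq\#(L\cap\Gamma_F). \]

Let \(O\subset L\) be a small coordinate ball, and let \(b\geq0\) be a \(C^1\)-small smooth function with \(\{b>0\}=O\). Let \(\psi\in C_c^\infty(B)\) be a probability density. Take
\[ F=f+k^{-1}b(x)\sum_i\sin(kx_i+\theta_i), \]
and integrate the inequality against \(\psi(f)\,d\lambda(f)\,d\theta\), where \(\theta\in[0,2\pi]^n\). Fatou's lemma and the unsigned form of \eqref{eq:crofton} give \(\liminf_j\int_{L_j}\mathfrak d_k\geq\int_L\mathfrak d_k\), where
\[ \mathfrak d_k=\iint\psi(f)\,\delta_0\big(\xi-dF(x)\big)\,|\vartheta_F|\,d\lambda(f)\,d\theta . \]
After the substitution \(\theta\mapsto\theta-kx\) we have \(\partial_iF=\partial_if+b\cos\theta_i+O(1/k)\), and the Hessian of \(F\) is \(-kb\operatorname{diag}(\sin\theta_i)+O(1)\). So as \(k\to\infty\), the densities \((2k)^{-n}\mathfrak d_k\) converge uniformly to \(q\,|dx_1\cdots dx_n|\). Here \(q(x,\xi)\) is the \(\psi\)-probability that \(\xi-df(x)\in[-b(x),b(x)]^n\). Since the volumes are bounded,
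\[ \liminf_j\int_{L_j}q\,|dx|\geq\int_Lq\,|dx|. \]

We have \(0\leq q\leq1\), and \(q\) vanishes outside \(\pi^{-1}(O)\). It is supported as near to \(L\) as we wish when \(b\) and the support of \(\psi\) are small. As \(\psi\) concentrates at \(0\), \(q(x,0)\to1\) for \(x\in O\).

Given \(\epsilon>0\), take \(O\) small and use normal coordinates. The fibers are orthogonal to \(L\), so the density \(|dx|\) is at most \(1+\epsilon\) times the volume near \(O\). On \(O\) itself it is at least \(1-\epsilon\) times the volume. Hence
\[ \liminf_j\vol\big(L_j\cap\pi^{-1}(O)\big)\geq\frac{1-\epsilon}{1+\epsilon}\,\vol(O). \]
Sum over finitely many disjoint balls which cover \(L\) up to volume \(\epsilon\), and let \(\epsilon\to0\).
\end{proof}

\section{Local minimizers}\label{sec:min}
\subsection{The second variation}
Let the metric be compatible, and write \(dv\) for the volume density of \(L\) and for its pullback. A Lagrangian plane at \((x,\xi)\) which is transverse to the fiber is the graph of a symmetric tensor \(S\) over the horizontal plane. For \(\Gamma_f\) we have \(S=\nabla^2f\). At \(\xi=0\) the volume density of this plane is \(\sqrt{\det(1+S^2)}\,dv\). In general it is
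\begin{equation}\label{eq:taylor}
\Big(1+\langle Y,\xi\rangle+\tfrac12|S|^2+W(\xi,S)+O(|\xi|^3+|S|^3)\Big)dv .
\end{equation}
Here \(Y\) is a vector field on \(L\), and \(W\) is the sum of a quadratic form in \(\xi\) and a bilinear form in \(\xi\) and \(S\).

Thus \(L\) is stationary when \(\operatorname{div}Y=0\), and stable when
\[ Q(f)=\int_L\Big(\tfrac12|\nabla^2f|^2+W(df,\nabla^2f)\Big)dv\geq0 \]
for all \(f\). By ellipticity, the kernel \(\cK\) of \(Q\) on \(H^2(L)\) is a finite dimensional space of smooth functions. Rigidity says that each \(h\in\cK\) extends to a Hamiltonian \(\hat h\) which generates isometries. We choose \(\hat h\) linearly in \(h\).

\subsection{Clifford tori}
For the product of unit circles in \(\C^n\) the radii are \(\sqrt{1+2\xi_i}\), so \(W=\frac12(\sum\xi_i)^2-|\xi|^2\). On the Fourier mode \(k\in\Z^n\), the form \(Q\) is a positive multiple of
\[ |k|^4-2|k|^2+\Big(\sum k_i\Big)^2. \]
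This is non-negative, and it vanishes only for \(k=0\), \(\pm e_i\) and \(e_i-e_j\). These modes come from constants, translations and unitary rotations.

The Clifford torus in \(\CP^n\), with holomorphic sectional curvature 4, is minimal. By \cite{Oh90},
\[ 2Q(f)=\int\big((\Delta f)^2-2(n+1)|df|^2\big)\,dv. \]
The Fourier modes are the \(k\in\Z^{n+1}\) with \(\sum k_i=0\), and the corresponding eigenvalue of the Laplacian is \((n+1)|k|^2\). So \(Q\geq0\), and \(\cK\) is spanned by the real and imaginary parts of the functions \(z_i\bar z_j/|z|^2\), which generate isometries. Hence both tori are stationary, stable and rigid.

\subsection{Proof of Theorem \ref{thm:oh}}
Suppose instead that \(d(L,L_j)\to0\) and \(\vol(L_j)<\vol(L)\). Let \(\Lambda_j\) be the part in \(U_0\times J\) of a \(\delta_j\)-lift, where \(\delta_j\to0\). We identify \(\Lambda_j\) with an open subset of \(L_j\), and measure volumes there. Put \(\varrho=(t^2+|\xi|^2)^{1/2}\). Call a point of \(\Lambda_j\) \emph{\(\eta\)-flat} if \(dv\) is positive on its tangent plane and \(|S|<\eta\).

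\medskip\noindent\emph{Step 1: concentration.}
Let \(\alpha\) be as in \eqref{eq:alpha}. By Theorem \ref{thm:forms}, \(\int_{\Lambda_j}g\,\alpha\to\int_Lg\,dv\) for every \(g\in C^\infty(L)\). The form \(\alpha\) equals 1 on a unit \(n\)-vector only when that vector is positively tangent to \(L\times\{0\}\). Taking \(g=1\) and using \(\vol(L_j)<\vol(L)\), we find that for every \(\eta>0\),
\begin{equation}\label{eq:conc}
\vol\big(L_j\setminus\{\eta\text{-flat points with }\varrho<\eta\}\big)\longrightarrow0 .
\end{equation}
Now let \(\beta\) be any compactly supported twisted form on \(U_0\times J\), and define \(g\) by \(\beta|_{L\times\{0\}}=g\,dv\). By \eqref{eq:conc}, \(\int_{\Lambda_j}(\beta-g\alpha)\to0\). Thus \(\Lambda_j\to L\times\{0\}\) as currents.

\medskip\noindent\emph{Step 2: normalization.}
For small \(h\in\cK\), the time-one map of \(\hat h\) lifts near \(L\times\{0\}\) to a contactomorphism \(\Psi_h\), by the equation \(\dot t=\xi\dot x-\hat h\). Fix a cutoff \(\zeta\) with small support, equal to 1 near \(L\times\{0\}\). Consider the maps from a neighborhood of \(0\in\cK\) to \(\cK^*\) given by
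\[ h\longmapsto\Big(h'\mapsto\int_{\Psi_h(\Lambda_j)}\zeta\,t\,h'\,dv\Big). \]
They converge uniformly to the corresponding map for \(L\times\{0\}\). That map vanishes at \(0\), and its derivative there is minus the \(L^2\) pairing. By degree theory, the \(j\)th map has a zero \(h_j\), with \(h_j\to0\).

Replace \(L_j\) and \(\Lambda_j\) by their images under the corresponding maps, keeping \(\Lambda_j\) only in a fixed neighborhood of \(L\times\{0\}\). The volumes and the conclusions of Step 1 are unchanged, and now
\begin{equation}\label{eq:orth}
\int_{\Lambda_j}\zeta\,t\,h'\,dv=0\qquad\text{for all }h'\in\cK .
\end{equation}

\medskip\noindent\emph{Step 3: cutting.}
Fix a small \(\eta>0\). From now on the constants \(c,C>0\) are independent of \(\eta\) and \(j\). For \(r\leq\eta^3\) let \(T_r=\Lambda_j\cap\{\varrho\leq r\}\), and let \(G_r\subset T_r\) be the set of \(\eta\)-flat points. Put
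\[ b(r)=\vol(L_j\setminus G_r),\qquad e(r)=\int_{G_r}\big(t^2+|\xi|^2+|S|^2\big)\,dv. \]
Along \(\Lambda_j\) we have \(|d\varrho|\leq C\). At flat points \(|d\varrho|\leq C(|S|+|\xi|)\), because \(dt=\xi\,dx\). So \(\int_{T_{\eta^3}}|d\varrho|^2\leq C(b(r)+e(r))\) for every \(r\).

Let \(r_0=\eta^3\exp(-2/\eta^3)\). Define \(P(r)=\big(\frac12\eta^3\log(r/r_0)\big)^2\) on \([r_0,\eta^3]\), and \(P=0\) below \(r_0\). Then \(P'\) is a probability density on \([r_0,\eta^3]\), and \(rP'=\eta^3\sqrt P\). The coarea formula gives
\begin{align*}
\int_{r_0}^{\eta^3}r\vol(\partial T_r)\,P'(r)\,dr&=\eta^3\int_{T_{\eta^3}}\sqrt{P(\varrho)}\,|d\varrho|\leq\eta^3\int_{T_{\eta^3}}\big(P(\varrho)+|d\varrho|^2\big)\\
&\leq C\eta^3\int_{r_0}^{\eta^3}\big(b(r)+e(r)\big)P'(r)\,dr .
\end{align*}
In the last step we used that a point with \(\varrho>r\) is counted in \(b(r)\). So we may choose a regular value \(r\in[r_0,\eta^3]\) for which, dropping \(r\) from the notation,
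\begin{equation}\label{eq:bdry}
r\vol(\partial T)\leq C\eta^3(b+e).
\end{equation}
By \eqref{eq:conc}, \(b+e\to0\) as \(j\to\infty\) with \(\eta\) fixed.

Let \(\deg(x)\) be the signed number of points of \(T\) over \(x\). This function has integer values, and its mean tends to 1. Its total variation is at most \(C\vol(\partial T)\leq C(b+e)/r_0\). By the Poincar\'e inequality, \(\deg\to1\) in \(L^1\). If \(n=1\), then \(\deg=1\) almost everywhere for large \(j\). If \(n\geq2\), integrality and the Sobolev inequality give
\[ \int_L|{\deg}-1|\,dv\leq\int_L|{\deg}-1|^{\frac n{n-1}}\,dv\leq C\Big(\frac{b+e}{r_0}\Big)^{\frac n{n-1}}. \]
In either case, for large \(j\),
\begin{equation}\label{eq:deg}
\int_L|{\deg}-1|\,dv\leq\eta^3(b+e).
\end{equation}

\medskip\noindent\emph{Step 4: comparison of volumes.}
Since \(\operatorname{div}Y=0\), we have \(\langle Y,\xi\rangle\,dv=d(t\,\iota_Ydv)\) on \(T\). So Stokes' theorem, \eqref{eq:bdry} and \eqref{eq:deg} give
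\[ \Big|\int_T\big(1+\langle Y,\xi\rangle\big)dv-\vol(L)\Big|\leq C\eta^3(b+e). \]
On \(T\setminus G\) this integrand is at most \(1-c\eta^2\) times the volume element, because \(|\xi|\leq\eta^3\). On \(G\) we use \eqref{eq:taylor}. For small \(\eta\), the assumption \(\vol(L_j)<\vol(L)\) then yields
\begin{equation}\label{eq:energy}
c\eta^2b+\int_G\Big(\tfrac12|S|^2+W(\xi,S)\Big)dv<C\eta\,e .
\end{equation}
In particular \(e>0\) and \(b\leq C\eta^{-2}e\).

Let \(X\subset L\) be the set of points which have exactly one preimage in \(T\), that preimage being flat. Let \(T'\) be the part of \(T\) not lying over \(X\). For a generic \(x\notin X\), let \(n_1\) and \(n_2\) count its preimages in \(G\) and in \(T\setminus G\). Then \(n_1\leq\deg(x)+n_2\), and if \(n_2=0\) then \(n_1=\deg(x)\neq1\). So \(n_1\leq2|{\deg(x)}-1|+2n_2\). With \eqref{eq:bdry} and \eqref{eq:deg}, this gives
\begin{equation}\label{eq:errors}
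b+\vol(T')+r\vol(\partial T)\leq C\eta^{-2}e .
\end{equation}

\medskip\noindent\emph{Step 5: the limit.}
Now let \(\eta\to0\), choosing \(j=j(\eta)\) so large that all of the above holds and \(e\leq\eta^5\). Then \(\eta^{-2}e=o(\sqrt e)\).

Over \(X\), the quantities \(t,\xi,S\) are functions of \(x\). Extend them by zero to \(\bar t,\bar\xi,\bar S\) on \(L\), and put \(u=(\bar t,\bar\xi)\). Let \(\tilde u(x)\) be the signed sum of \((t,\xi)\) over all the preimages of \(x\) in \(T\). By Stokes' theorem on \(T\) and \eqref{eq:errors},
\begin{equation}\label{eq:bv}
\nabla\tilde u=(\bar\xi,\bar S)+\nu,\qquad \|\tilde u-u\|_{L^1}+\|\nu\|\leq C\eta^{-2}e,
\end{equation}
where \(\nu\) is a measure and \(\|\nu\|\) is its mass.

We claim that \(u/\sqrt e\) is precompact in \(L^2\). Let \(M_\ell\) be a mollifier at scale \(\ell\). The difference \(\tilde u-M_\ell\tilde u\) is obtained from \(\nabla\tilde u\) by an integral operator of norm \(O(\ell)\), both on \(L^2\) and from measures to \(L^1\). So by \eqref{eq:bv}, \(u-M_\ell u=u_1+u_2\), where \(\|u_1\|_{L^2}\leq C\ell\sqrt e\) and \(\|u_2\|_{L^1}\leq C\eta^{-2}e\). Pair this identity with \(u-M_\ell u\), which is bounded pointwise by \(C\eta^3\). We get
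\[ \|u-M_\ell u\|^2_{L^2}\leq C(\ell^2+\eta)\,e . \]
Each \(M_\ell\) is a compact operator, so the claim follows.

Pass to a subsequence. By \eqref{eq:bv}, there is \(f\in H^2(L)\) such that \(u/\sqrt e\to(f,df)\) strongly in \(L^2\) and \(\bar S/\sqrt e\to\nabla^2f\) weakly. We may also assume that \(e^{-1}\int_G|S|^2dv\) converges, to some \(s\geq\|\nabla^2f\|^2_{L^2}\).

By \eqref{eq:errors}, the integral of \(t^2+|\xi|^2\) over \(G\cap T'\) is at most \(C\eta^4e\). By the Cauchy--Schwarz inequality, the integral of \(W\) over this set is then \(o(e)\). So the definition of \(e\) and the inequality \eqref{eq:energy} give, in the limit,
\[ \|f\|_{L^2}^2+\|df\|_{L^2}^2+s=1,\qquad Q(f)+\tfrac12\big(s-\|\nabla^2f\|_{L^2}^2\big)\leq0 . \]
By stability, both terms in the second relation vanish. Thus \(f\in\cK\), and the first relation shows that \(f\neq0\).

On the other hand, \eqref{eq:orth} and \eqref{eq:errors} give \(\int_L\bar t\,h'\,dv=o(\sqrt e)\) for every \(h'\in\cK\). So \(f\) is orthogonal to \(\cK\). This contradiction proves Theorem \ref{thm:oh}. \qed

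\end{document}
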